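\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage{hyperref}

\def\Z{{\mathbb Z}} \def\R{{\mathbb R}} \def\Q{{\mathbb Q}}
\def\V{{\mathcal V}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Eliminating higher-multiplicity intersections\\ using three extra dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A map of a simplex to $\R^d$ is an {\it almost $r$-embedding} if no point is covered by the images of $r$ pairwise disjoint faces.
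Blagojevi\'c, Frick and Ziegler conjectured that for $r<d$ not a prime power the largest simplex having such a map is of dimension $r(d+1)-2$.
The metastable $r$-fold Whitney trick misses this value by an amount that grows linearly with $d$.
We reduce the gap to a constant.

{\bf Theorem.} {\it If $r$ is not a prime power, then for every $t$ the simplex with $rt$ vertices has an almost $r$-embedding in $\R^{t+2}$.}

For $r=6$, for all other $r\le33$ that are not prime powers, and for infinitely many further $r$, there is no almost $r$-embedding of this simplex in $\R^{t-1}$.
So for these $r$ the topological Tverberg number is determined up to an additive constant independent of the dimension.
For the fractional version of the problem we obtain such an answer for every $r$ that is not a prime power.
The proof shows that $r$-fold points admitting integer weights with sum $1$ can be eliminated by adding three coordinates to a map, with no restriction on dimensions or multiplicities.
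\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{s:main}

We show how to remove $r$-fold points of a map far outside the metastable range, and apply this to the topological Tverberg problem.

All maps of spaces are continuous, $r\ge2$ is an integer, and $[t]:=\{1,\ldots,t\}$.
By $K$ we denote a finite simplicial complex, and by $\Delta_N$ the $N$-dimensional simplex.
An {\bf $r$-tuple} of a map $f:K\to\R^d$ over a point $y$ is a sequence $x_1,\ldots,x_r\in f^{-1}y$ of points lying in pairwise disjoint faces.
A map having no $r$-tuples is an {\bf almost $r$-embedding}.
The {\bf topological Tverberg number} $N_r(d)$ is the least $N$ for which there is no almost $r$-embedding $\Delta_N\to\R^d$.

\begin{Remark}[motivation]\label{r:motiv}
(a) The topological Tverberg theorem states that $N_r(d)=(r-1)(d+1)$ when $r$ is a prime \cite{BSS} or a prime power \cite{Oz, Vo96}.
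For other $r$ this equality fails in high dimensions.
The failure was established by combining the $r$-fold Whitney trick of Mabillard and Wagner \cite{MW15} with results of \"Ozaydin, Gromov, Frick, Blagojevi\'c and Ziegler \cite{Oz, Gr10, Fr15, BFZ}; see also \cite{AMSW} and the survey \cite{Sk16}.

(b) This leaves the problem of finding $N_r(d)$ for $r$ not a prime power.
Blagojevi\'c, Frick and Ziegler conjectured that
$$N_r(d)=r(d+1)-1\quad\text{for}\quad d>r$$
\cite[Conjecture 5.5]{BFZ}.
The inequality `$\le$' is known if $r+1$ is a prime power or $2r+1$ is a prime \cite[\S3]{FS20}.
(The erratum to \cite{FS20} withdraws the proof for general $r$; it does not concern these two cases.)

(c) The strongest published lower bound for large $d$ known to us is due to Avvakumov, Karasev and Skopenkov \cite[Theorem 1.1]{AKS} (see \cite[\S1]{BFS} for a recent account):
$$N_r(d)\ge r(d+1)-r\Big\lceil\frac{d+2}{r+1}\Big\rceil-1.$$
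It rests on the deleted product criterion for $k$-complexes in $\R^d$ in the {\it metastable range} $rd\ge(r+1)k+3$; see Skopenkov \cite{Sk17} and Mabillard--Wagner \cite{MW16}.
In this range the codimension $d-k$ is at least $(k+3)/r$.
This is the source of the loss of about $d$ vertices.
\end{Remark}

Our main result says that the conjectured almost $r$-embeddings exist after $\R^d$ is replaced by $\R^{d+3}$.

\begin{Theorem}\label{t:main}
If $r$ is not a prime power, then for every $t\ge1$ there is an almost $r$-embedding $\Delta_{rt-1}\to\R^{t+2}$.
\end{Theorem}

Together with Remark \ref{r:motiv}.b this gives the following.

\begin{Corollary}\label{c:sharp}
Assume that $r$ is not a prime power, and that $r+1$ is a prime power or $2r+1$ is a prime.
Then
$$r(d-2)\le N_r(d)\le r(d+1)-1\quad\text{for every}\quad d\ge3.$$
The least dimension of a Euclidean space in which $\Delta_{rt-1}$ has an almost $r$-embedding is $t$, $t+1$ or $t+2$.
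\end{Corollary}

The second assumption holds for every $r\le33$ that satisfies the first one.
For example, $6d-12\le N_6(d)\le 6d+5$.
In $\R^{54}$ we obtain an almost $6$-embedding of $\Delta_{311}$, where \cite{AKS} gives one of $\Delta_{280}$, and there is none of $\Delta_{329}$.

The maps we construct have a stronger property, for which the matching obstruction holds for all $r$.
A point $y$ is a {\bf fractional $r$-fold point} of $f:K\to\R^d$ if the faces $\sigma$ with $y\in f\sigma$ can be given real weights $w_\sigma\ge0$ such that
$$\sum_\sigma w_\sigma=r\qquad\text{and}\qquad \sum_{\sigma\ni v}w_\sigma\le1\quad\text{for each vertex }v.$$
An $r$-tuple over $y$ gives such weights equal to $0$ or $1$.
So Theorem \ref{t:main} follows from part (a) of the next result.

\begin{Theorem}\label{t:frac}
(a) If $r$ is not a prime power, then for every $t\ge1$ there is a map $\Delta_{rt-1}\to\R^{t+2}$ without fractional $r$-fold points.

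(b) For every $r$ and $t$, any map $\Delta_{rt-1}\to\R^{t-1}$ has a fractional $r$-fold point.
\end{Theorem}

Part (b) is an easy consequence of the topological Tverberg theorem for large primes; it is included to show how close (a) is to being optimal.

The same method applies to arbitrary complexes.
For a map $g:K\to\R^d$ and $y\in\R^d$ denote by $Z_y\subset g^{-1}y$ the set of points that occur in $r$-tuples of $g$ over $y$.
Call $g$ {\bf $r$-weighted} if for every $y$ there is a locally constant function $\psi_y:Z_y\to\Z$ such that
$$\psi_y(x_1)+\ldots+\psi_y(x_r)=1\quad\text{for every $r$-tuple $x_1,\ldots,x_r$ over $y$}.$$
No relation between the functions $\psi_y$ for different $y$ is required.
If $g$ is finite-to-one, then this is just the solvability in integers of a linear system for each $y$.

\begin{Theorem}[Lifting]\label{t:lift}
If $r$ is not a prime power and $g:K\to\R^d$ is $r$-weighted, then there is a map $h:K\to\R^3$ such that $(g,h):K\to\R^{d+3}$ is an almost $r$-embedding.
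\end{Theorem}

Every almost $r$-embedding is $r$-weighted.
Thus, for any $K$, the least dimensions allowing an almost $r$-embedding and an $r$-weighted map differ by at most~$3$.
For prime powers $r$ the Lifting Theorem is false: the map $g:\Delta_{rt-1}\to\R^{t-1}$ of \S\ref{s:ded} is $r$-weighted, but for $t\ge3r-2$ there is no almost $r$-embedding $\Delta_{rt-1}\to\R^{t+2}$.

We do not find the exact value of $N_r(d)$.
We also do not prove the upper bound of Remark \ref{r:motiv}.b for any new $r$; for $r=34$, say, we prove sharpness up to a constant only in the fractional sense.

\begin{Remark}[the method and its relation to earlier work]\label{r:meth}
(a) Our map sends the simplex to a prism $\Delta_{t-1}\times\R^3$.
Such {\it prismatic} maps were introduced in \cite{MW15}, where the case $t=3(r-1)+1$ of Theorem \ref{t:main} is proved.
For that $t$ the $r$-tuples of a generic prismatic map are isolated, and they are cancelled by the $r$-fold Whitney trick.
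In the metastable range the $r$-tuples form families, but a generic map still has no $(r+1)$-fold points.
For large $t$ we meet a $(t-1)$-complex in $\R^{t+2}$, so that the multiplicities are unbounded and different $r$-tuples overlap.
We do not use any Whitney trick.

(b) If different $r$-tuples do not overlap, then the Lifting Theorem amounts to finding an equivariant map from a space with a free action of the permutation group to a sphere.
Such a map exists regardless of the dimension of the space \cite[\S2]{AKS}.
Theorem \ref{t:univ} below extends this phenomenon to arbitrary overlaps.
Lifting maps to embeddings by adding coordinates is studied in \cite{Me17}.

(c) The new idea is to replace a fiber of $g$ by a configuration of rational vectors in which every $r$-tuple has zero sum, and to construct $h$ for all such configurations at once.
The integer weights ensure that no vector vanishes when we pass to the quotient by a group of order coprime to a given divisor $m$ of $r$.
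Because of this, after inverting $m$, the obstructions for a configuration live in degrees below its rank (Lemma \ref{l:van}).
With three extra coordinates their coefficient groups vanish in these degrees (Lemma \ref{l:conn}).
Two coprime divisors of $r$ give two localized solutions, which are then glued together.

(d) Several standard ideas are used.
Treating the primes separately, by means of Sylow subgroups and transfer, goes back in this subject to \"Ozaydin \cite{Oz}.
Adding points one at a time, with estimates coming from the higher Blakers--Massey theorem \cite{Go92}, is the scheme of embedding calculus \cite{We99, GK15}.
The proof of Lemma \ref{l:van} follows the arguments of Brown and Quillen on posets of $p$-subgroups \cite{Br75, Qu78}.
Integer weights with sum $1$ are familiar from the relaxation of `1-in-3 versus not-all-equal' satisfiability, see e.g. \cite{BG19}.
\end{Remark}

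\section{Deduction of the main results from the Universal Lifting Theorem}\label{s:ded}

Let $\Lambda:=\{\lambda\in\R^t\ :\ \lambda_j\ge0,\ \lambda_1+\ldots+\lambda_t=1\}\cong\Delta_{t-1}$ and $\supp\lambda:=\{j\ :\ \lambda_j>0\}$.
For a vector $a\in\R^t$ and $J\subset[t]$ denote by $a|_J\in\R^J$ the projection of $a$.
A finite set of vectors is {\bf balanced} if its convex hull contains $0$.

\begin{Theorem}[Universal Lifting]\label{t:univ}
Let $r$ be not a prime power, $t\ge1$, and let $A$ be a non-empty finite set of integers congruent to $1$ modulo $r$.
Then there is a map $\gamma:\Lambda\times A^t\to\R^3$ such that for every $\lambda\in\Lambda$ and $J:=\supp\lambda$

(\ref{t:univ}.1) $\gamma(\lambda,a)=\gamma(\lambda,a')$ whenever $a|_J=a'|_J$, and

(\ref{t:univ}.2) for every $z\in\R^3$ the set $\{a|_J\ :\ \gamma(\lambda,a)=z\}$ is not balanced.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{t:frac}.a assuming Theorem \ref{t:univ}]
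Label the vertices of $\Delta_{rt-1}$ by pairs $(j,i)\in[t]\times[r]$, and denote the barycentric coordinates by $x_{j,i}$.
The $r$ vertices with a given $j$ form the {\it $j$-th cluster}.
Define
$$g:\Delta_{rt-1}\to\Lambda\quad\text{by}\quad g(x)_j:=x_{j,1}+\ldots+x_{j,r}.$$
Let $Z$ be the union of the faces having at most one vertex in each cluster.
Take $A:=\{1,1-r\}$ and the map $\gamma$ of Theorem \ref{t:univ}.
For $x\in Z$ define $a(x)\in A^t$ and $h(x)\in\R^3$ by
$$a(x)_j:=\begin{cases}1-r,& x_{j,1}>0,\\ 1,& x_{j,1}=0,\end{cases}\qquad h(x):=\gamma(g(x),a(x)).$$
Let $\tau$ be a maximal face of $Z$, and $x_\tau$ its barycenter.
By (\ref{t:univ}.1) we have $h(x)=\gamma(g(x),a(x_\tau))$ for all $x\in\tau$.
So $h$ is continuous on $Z$.
Extend $h$ to a map $\Delta_{rt-1}\to\R^3$, and let
$$f:=(g,h):\Delta_{rt-1}\to\Lambda\times\R^3\subset\R^{t+2}.$$

Suppose that $(\lambda,z)$ is a fractional $r$-fold point of $f$.
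For each face $\sigma$ of positive weight $w_\sigma$ choose $x_\sigma\in\sigma$ with $f(x_\sigma)=(\lambda,z)$.
Take any $j\in J:=\supp\lambda$.
Each of these faces has at least one vertex in the $j$-th cluster.
The total weight is $r$, and each of the $r$ vertices of the cluster carries weight at most $1$.
Hence each of these faces has exactly one vertex in the cluster, and each vertex of the cluster carries weight exactly $1$.
The coordinate of $x_\sigma$ at its vertex in the cluster equals $\lambda_j>0$.
The coordinates of $x_\sigma$ in the clusters outside $J$ are zeros.
Therefore $x_\sigma\in Z$, and
$$\sum_\sigma w_\sigma\, a(x_\sigma)_j=r-r\cdot1=0\quad\text{for each}\quad j\in J.$$
Thus the vectors $a(x_\sigma)|_J$ form a balanced set.
Since $\gamma(\lambda,a(x_\sigma))=z$ for every $\sigma$, this contradicts (\ref{t:univ}.2).
\end{proof}

The map $g$ above is $r$-weighted.
Indeed, the same count shows that $Z_\lambda$ is contained in the finite set $Z\cap g^{-1}\lambda$.
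We can choose $j\in\supp\lambda$, and set $\psi_\lambda(x):=1$ if $x_{j,1}>0$ and $\psi_\lambda(x):=0$ otherwise.

\begin{proof}[Proof of Theorem \ref{t:frac}.b]
Let $f:\Delta_{rt-1}\to\R^{t-1}$ be a map, $p$ a prime, and $s:=\lceil p/r\rceil$.
Compose $f$ with a simplicial map $\Delta_{srt-1}\to\Delta_{rt-1}$ that is $s$-to-one on the vertices.
We have $srt-1\ge(p-1)t$.
So by the topological Tverberg theorem the composition has a $p$-tuple.
Hence there are $p$ faces of $\Delta_{rt-1}$, possibly with repetitions, whose $f$-images have a common point, and such that every vertex belongs to at most $s$ of them.
Give weight $1/s$ to each occurrence of a face.
Then every vertex carries weight at most $1$, and the total weight $p/s$ tends to $r$ as $p\to\infty$.
Pass to a sequence of primes for which the set of faces used is constant and the weights converge.
The limit gives a fractional $r$-fold point.
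\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lift} assuming Theorem \ref{t:univ}]
The set of all $r$-tuples of $g$ is a compact subset of $K^r$.
Hence the sets $Z_y$ and their union $Z$ are compact.
Extend each $\psi_y$ to a function $K\to\Z$ that takes finitely many values and is locally constant on an open neighborhood $V_y$ of $Z_y$.
By compactness, $y$ has an open neighborhood $U_y$ such that every $r$-tuple over a point of $U_y$ lies in $V_y$ and satisfies $\psi_y(x_1)+\ldots+\psi_y(x_r)=1$.

Cover $gK$ by finitely many sets $U_1,\ldots,U_t$ of this kind, and denote the corresponding functions by $\psi_1,\ldots,\psi_t$.
Take a partition of unity $\lambda:gK\to\Lambda$ such that the closed support of $\lambda_j$ lies in $U_j$.
Let $A$ be the set of all values of the functions $1-r\psi_j$.
For $x\in Z$ set
$$a(x):=(1-r\psi_1(x),\ldots,1-r\psi_t(x))\quad\text{and}\quad h(x):=\gamma(\lambda(gx),a(x)).$$
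Near any point of $Z$, for each $j$ either $\psi_j$ is constant or $\lambda_j\circ g$ is zero.
So $h$ is continuous by (\ref{t:univ}.1).
Extend $h$ to $K$ by the Tietze theorem.

For an $r$-tuple $x_1,\ldots,x_r$ of $g$ over $y$ we have $a(x_1)_j+\ldots+a(x_r)_j=0$ whenever $\lambda_j(y)>0$.
So by (\ref{t:univ}.2) the points $h(x_1),\ldots,h(x_r)$ are not all equal.
\end{proof}

\section{Proof of the Universal Lifting Theorem}\label{s:univ}

A {\bf configuration} is a finite, possibly empty, set $S$ of non-zero vectors in $\Q^\infty$.
Denote by $\langle S\rangle$ its linear span over $\Q$, and set $\rk S:=\dim\langle S\rangle$.
A {\bf morphism} $S\to S'$ is a map of sets that extends to a linear map $\langle S\rangle\to\langle S'\rangle$.

For an integer $m\ge2$, a linear function $\varphi:\langle S\rangle\to\Q$ is {\bf $m$-good} if $\varphi(v)\in1+m\Z$ for every $v\in S$.
Let $\V_m$ be the category of configurations having an $m$-good function, with all morphisms between them.
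A subset of an object of $\V_m$ is again an object of $\V_m$.
If $m'\ge2$ divides $m$, then $\V_m\subset\V_{m'}$.

Define the {\bf space of colorings} of a configuration $S$ by
$$C(S):=\{h:S\to\R^3\ :\ h\text{ is not constant on any balanced subset of }S\}.$$
The image of a balanced set under a morphism is balanced.
So $C$ is a contravariant functor.
A balanced subset of $S$ is linearly dependent, and has at least two elements.
Thus $C(S)$ is the complement in $(\R^3)^S$ of finitely many linear subspaces of codimensions at least $3$.
In particular, $C(S)$ is non-empty and simply connected.

We identify a space with its singular simplicial set when needed, and use homotopy limits in the sense of \cite[Chapter XI]{BK72}.
For a simply connected space $Y$ denote by $Y[1/m]$ its Bousfield--Kan localization at the ring $\Z[1/m]$.
It is natural both in $Y$ and in the ring.
The map $Y\to Y[1/m]$ tensors the homotopy groups and the reduced homology groups with $\Z[1/m]$ \cite[Chapter V, \S3]{BK72}.

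\begin{Proposition}\label{p:local}
For every $m\ge2$ the space $\holim\limits_{S\in\V_m^{op}}C(S)[1/m]$ is non-empty and path connected.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{t:univ} assuming Proposition \ref{p:local}]
Write $r=bc$, where $b,c\ge2$ are coprime.
The sequence $0\to\Z\to\Z[1/b]\oplus\Z[1/c]\to\Z[1/r]\to0$ is exact, and remains exact after tensoring with any abelian group.
Hence, by the exact homotopy sequence of a homotopy pullback, the natural square
$$\begin{array}{ccc} C(S)&\longrightarrow& C(S)[1/b]\\ \downarrow&&\downarrow\\ C(S)[1/c]&\longrightarrow& C(S)[1/r]\end{array}$$
is a homotopy pullback for every $S$.
So the square of homotopy limits over $\V_r^{op}$ is a homotopy pullback as well.
Its upper right and lower left spaces are non-empty, by Proposition \ref{p:local} for $m=b$ and $m=c$ followed by restriction to $\V_r$.
Its lower right space is path connected, by Proposition \ref{p:local} for $m=r$.
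Therefore $\holim_{\V_r^{op}}C$ is non-empty.

For each non-empty $J\subset[t]$ the set $A^J\subset\Q^J\subset\Q^\infty$ is an object of $\V_r$, because any coordinate function on it is $r$-good.
For $J\subset J'$ the projection $A^{J'}\to A^J$ is a morphism.
By restriction we obtain a point of the homotopy limit of the diagram $J\mapsto C(A^J)$.
The nerve of the poset of non-empty subsets of $J$ is the barycentric subdivision of the face $\Lambda_J:=\{\lambda\in\Lambda\ :\ \supp\lambda\subset J\}$.
So this point is a collection of maps $\gamma_J:\Lambda_J\to C(A^J)$ such that
$$\gamma_{J'}(\lambda)(a)=\gamma_J(\lambda)(a|_J)\quad\text{for}\quad J\subset J',\ \lambda\in\Lambda_J,\ a\in A^{J'}.$$
Set $\gamma(\lambda,a):=\gamma_{[t]}(\lambda)(a)$.
Then $\gamma(\lambda,a)=\gamma_J(\lambda)(a|_J)$ for $J=\supp\lambda$.
This gives (\ref{t:univ}.1) and (\ref{t:univ}.2).
\end{proof}

Proposition \ref{p:local} follows from two lemmas, which are proved in \S\ref{s:conn} and \S\ref{s:van}.
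A map is {\it $k$-connected} if all its homotopy fibers are $(k-1)$-connected.

\begin{Lemma}[Connectivity]\label{l:conn}
For every non-empty configuration $S$ and $m\ge2$ the restriction map
$$C(S)[1/m]\to\holim_{T\subsetneq S}C(T)[1/m]$$
is $(\rk S+1)$-connected.
The homotopy groups of its homotopy fiber are $\Z[1/m]$-modules.
\end{Lemma}

For $S\in\V_m$ let $P(S)$ be the poset of those non-zero subspaces $W\subset\langle S\rangle$ on which some $m$-good function vanishes.
The finite group $\Aut S$ acts on this poset, and so on its order complex $|P(S)|$.
The order complex may be infinite or empty; the cone over the empty set is a point.
For a group $G$ and a $G$-module $\pi$ we denote by $H^n_G(\,\cdot\,;\pi)$ the cohomology of the Borel construction with local coefficients $\pi$.

\begin{Lemma}[Vanishing]\label{l:van}
Let $S\in\V_m$ be non-empty, $G:=\Aut S$, and let $\pi$ be a $\Z[1/m]$-module with an action of $G$.
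Then
$$H^n_G(\Cone|P(S)|,|P(S)|;\pi)=0\quad\text{for every}\quad n\ge\rk S.$$
\end{Lemma}

\begin{proof}[Proof of Proposition \ref{p:local} assuming Lemmas \ref{l:conn} and \ref{l:van}]
{\it Organization of the induction.}
Call a morphism of $\V_m$ an {\it injection} if its linear extension is injective, and a {\it surjection} if it is surjective as a map of sets.
Set $\deg S:=|S|+\rk S$.
The following properties are immediate.

$\bullet$ Every morphism is a surjection followed by an injection (factor through the image), uniquely up to a unique isomorphism.

$\bullet$ The isomorphisms are exactly the morphisms that are both injections and surjections.
Other injections raise the degree, and other surjections lower it.

$\bullet$ Injections are monomorphisms, and surjections are epimorphisms.

Thus $\V_m^{op}$ is a generalized Reedy category in the sense of Berger and Moerdijk \cite[Definition 1.1]{BM11}.

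The non-invertible injections to $S$ form a category equivalent to the poset of subsets $T\subsetneq S$.
The non-invertible surjections from $S$ form a category equivalent to $P(S)$.
Indeed, such a surjection is determined up to a unique isomorphism by the kernel $W$ of its linear extension, and the pullback of an $m$-good function vanishes on $W$.
Conversely, for $W\in P(S)$ the image $S/W$ of $S$ in $\langle S\rangle/W$ has an $m$-good function, and hence consists of non-zero vectors.

So for a functor $X$ from $\V_m^{op}$ to simplicial sets the matching and latching objects are
$$M_SX=\lim_{T\subsetneq S}X(T)\quad\text{and}\quad L_SX=\operatorname*{colim}_{W\in P(S)}X(S/W).$$
By \cite[Theorem 1.6]{BM11} such functors form a model category with the following properties.
The weak equivalences are the objectwise ones.
A functor $X$ is fibrant if every map $X(S)\to M_SX$ is a Kan fibration.
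A functor $Q$ is cofibrant if every map $L_SQ\to Q(S)$ is injective and $\Aut S$ acts freely on the simplices outside its image.

Take a fibrant replacement $X$ of the functor $C[1/m]$, and a cofibrant replacement $Q$ of the one-point functor.
The set of path components of the homotopy limit in question is the set of morphisms from the one-point functor to $C[1/m]$ in the homotopy category of diagrams \cite[Chapter XI, \S8]{BK72}.
So it is the set of natural transformations $Q\to X$ up to homotopies $Q\times\Delta_1\to X$.

We construct a natural transformation by induction on $\deg S$, taking one $S$ in each isomorphism class.
Suppose that it is defined on all objects of smaller degree.
It then gives the horizontal arrows of the commutative square
$$\begin{array}{ccc} L_SQ&\longrightarrow& X(S)\\ \downarrow&&\downarrow\\ Q(S)&\longrightarrow& M_SX,\end{array}$$
which is equivariant with respect to $G:=\Aut S$.
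Extensions to $S$ are the $G$-equivariant diagonal maps $Q(S)\to X(S)$ making both triangles commute.
For $S=\emptyset$ the group $G$ is trivial and $X(S)$ is a contractible Kan complex, so there is no obstruction either to extension of maps or to extension of homotopies.
Assume now that $S\ne\emptyset$.

\smallskip
{\it The coefficients.}
Since $X$ is fibrant, the limit $M_SX$ is a homotopy limit.
So by Lemma \ref{l:conn} the fiber $F$ of $X(S)\to M_SX$ is $(\rk S)$-connected; in particular, $F$ is simply connected.
Pull this fibration back to the contractible space $Q(S)$.
The total space of the pullback is a $G$-space homotopy equivalent to $F$.
This makes each $\Z[1/m]$-module $\pi_nF$ a $G$-module.

We need to extend an equivariant section of the pullback from $L_SQ$ to $Q(S)$.
The action of $G$ is free outside $L_SQ$.
Hence the successive obstructions lie in the groups
$$H^{n+1}_G(Q(S),L_SQ;\pi_nF),\qquad n\ge\rk S+1.$$

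\smallskip
{\it The cohomology.}
Consider the diagram $W\mapsto Q(S/W)$ on the poset $P(S)$, which has finite height.
Its latching maps are the injective maps $L_{S/W}Q\to Q(S/W)$.
So its colimit $L_SQ$ is a homotopy colimit.
All the spaces of the diagram are contractible.
Therefore $L_SQ$ is connected with $|P(S)|$ by $G$-maps that are weak equivalences, through the homotopy colimit over the category of non-invertible surjections from $S$.
Since $Q(S)$ is contractible, we obtain
$$H^*_G(Q(S),L_SQ;\pi_nF)\cong H^*_G(\Cone|P(S)|,|P(S)|;\pi_nF).$$
By Lemma \ref{l:van} all the obstruction groups are zero.
Thus a natural transformation $Q\to X$ exists.

\smallskip
{\it Uniqueness.}
Given two natural transformations, construct a homotopy between them by the same induction.
We now extend a section from $Q(S)\times\partial\Delta_1\cup L_SQ\times\Delta_1$ to $Q(S)\times\Delta_1$.
The obstructions lie in the groups $H^n_G(Q(S),L_SQ;\pi_nF)$ for $n\ge\rk S+1$.
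These are also zero by Lemma \ref{l:van}.
\end{proof}

\section{Proof of the Connectivity Lemma}\label{s:conn}

We use the following form of the higher Blakers--Massey theorem.

\begin{Theorem}[Goodwillie {\cite[Theorem 2.5]{Go92}}]\label{t:bm}
Let $S$ be a non-empty finite set, and $Y$ a covariant functor from the poset of its subsets to spaces.
Suppose that for every non-empty $T\subset S$ the map
$$\hocolim_{T'\subsetneq T}Y(T')\to Y(T)$$
is $k(T)$-connected, where $k(T')\le k(T)$ for $T'\subset T$.
Then the map $Y(\emptyset)\to\holim_{T\ne\emptyset}Y(T)$ is $k$-connected, where $k$ is the minimum of $1-|S|+\sum_\alpha k(T_\alpha)$ over all partitions $\{T_\alpha\}$ of $S$ into non-empty sets.
\end{Theorem}

\begin{Lemma}\label{l:cocart}
Let $T$ be a non-empty subset of a configuration $S$.
Then the relative homology groups of the map
$$\hocolim_{T'\subsetneq T}C(S-T')\to C(S-T)$$
are zero in degrees at most $|T|+\rk T$.
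\end{Lemma}

\begin{proof}
{\it Reduction to simplicial complexes.}
For $U\subset T$ let $O_U$ be the set of maps $h:S\to\R^3$ whose restriction to $(S-T)\cup U$ belongs to $C((S-T)\cup U)$.
This is an open subset of $(\R^3)^S$, and $O_U\subset O_{U'}$ for $U\supset U'$.
The restriction $O_U\to C((S-T)\cup U)$ is a homotopy equivalence, natural in $U$.
So the relative homology in question is the homology of the total complex
$$\mathbf K:=\bigoplus_{U\subset T}\mathrm{Sing}_*(O_U)[\,|U|\,].$$
Here the singular chain complex of $O_U$ is shifted up by $|U|$, and the second differential is the alternating sum of the maps induced by the inclusions $O_U\subset O_{U-\{u\}}$.

Let $\Omega_c\subset(\R^3)^S$ be the open set of maps taking at least $|S|-c$ different values.
Filter $\mathbf K$ by intersecting all $O_U$ with $\emptyset=\Omega_{-1}\subset\Omega_0\subset\ldots\subset\Omega_{|S|-1}=(\R^3)^S$.
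For a partition $\rho$ of $S$ into $|S|-c$ blocks let $E_\rho$ be the set of maps whose non-empty level sets are exactly these blocks.
Then $\Omega_c-\Omega_{c-1}$ is the disjoint union of the sets $E_\rho$.
Each of them is a closed submanifold of $\Omega_c$ of codimension
$$3c=3\sum_{B\in\rho}(|B|-1)$$
with a trivial normal bundle.

Each $E_\rho$ is either contained in $O_U$ or disjoint from it.
If $E_\rho\not\subset O_\emptyset$, then $E_\rho$ misses every $O_U$; we discard such partitions.
For the remaining ones, $L_\rho:=\{U\subset T\ :\ E_\rho\subset O_U\}$ is a simplicial complex, possibly consisting of the empty face only.
The Thom isomorphism gives isomorphisms
$$H_i(O_U\cap\Omega_c,O_U\cap\Omega_{c-1})\cong\bigoplus_{\rho\,:\ U\in L_\rho}H_{i-3c}(E_\rho),$$
natural in $U$, where $\rho$ has $|S|-c$ blocks.
Hence the $c$-th quotient of our filtration has a spectral sequence whose second page is the sum of the groups
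$$\widetilde H_{j-1}(L_\rho;H_q(E_\rho)),\qquad j,q\ge0,$$
placed in total degree $3c+q+j$.
It remains to show that these groups are zero whenever $3c+j\le|T|+\rk T$.

\smallskip
{\it The estimate.}
The complex $L_\rho$ is the join, over the blocks $B$ of $\rho$ that meet $T$, of the complexes
$$L_B:=\{U\subset B\cap T\ :\ (B-T)\cup U\text{ is not balanced}\}.$$
If one of these blocks is not balanced, then its $L_B$ is a non-empty simplex, and so $L_\rho$ is contractible.
So assume that all of them are balanced.
For each of them we then have
$$|B|-1\ge1\quad\text{and}\quad |B|-1\ge\rk B\ge\rk(B\cap T).$$

Let $s$ be the number of blocks contained in $T$.
For such a block $L_B$ has a vertex, because $0\notin S$.
A join having at least $s$ non-empty factors has no reduced homology in degrees below $s-1$.
So we may assume that $j\ge s$.

For a block $B\subset T$ we have
$$3(|B|-1)+1=|B|+(|B|-1)+(|B|-1)\ge|B\cap T|+\rk(B\cap T)+1.$$
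For a block $B$ that meets $T$ but is not contained in $T$ we have $|B|-1\ge|B\cap T|$, so
$$3(|B|-1)\ge|B\cap T|+\rk(B\cap T)+1.$$
At least one block meets $T$, and the rank is subadditive.
Summing these inequalities, we obtain
$$3c+j\ge3c+s\ge|T|+\rk T+1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:conn}]
Set $Y(T):=C(S-T)[1/m]$ and $k(T):=|T|+\rk T$.
The function $k$ is monotone.
Localization tensors the relative homology groups of Lemma \ref{l:cocart} with $\Z[1/m]$.
So for non-empty $T$ the map $\hocolim_{T'\subsetneq T}Y(T')\to Y(T)$ has zero relative homology in degrees at most $k(T)$.
Its target is simply connected.
So is its source, being a homotopy colimit of simply connected spaces over a poset with a least element.
By the relative Hurewicz theorem this map is $k(T)$-connected.
For any partition $\{T_\alpha\}$ of $S$ we have
$$1-|S|+\sum_\alpha k(T_\alpha)=1+\sum_\alpha\rk T_\alpha\ge1+\rk S.$$
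Thus the first assertion follows from Theorem \ref{t:bm}.

Base the cube $Y$ by a point of $Y(\emptyset)$.
The homotopy fiber in question is obtained by taking homotopy fibers successively in the $|S|$ directions of the cube.
Multiplication by $m$ is bijective on $\pi_n$, $n\ge2$, for every space $Y(T)$.
By the exact homotopy sequence and the five lemma, this property passes to homotopy fibers.
The fiber in question is simply connected, so the second assertion follows.
\end{proof}

\section{Proof of the Vanishing Lemma}\label{s:van}

Write $P:=P(S)$.
An $m$-good function is non-zero, so all elements of $P$ are proper non-zero subspaces of $\langle S\rangle$.
Hence
$$\dim\Cone|P|\le\rk S-1.$$
The next lemma is the place where the congruences in the definition of $\V_m$ are essential.

\begin{Lemma}\label{l:fixed}
If $H\subset\Aut S$ is a non-trivial subgroup whose order is coprime to $m$, then the fixed point set $|P|^H=|P^H|$ is non-empty and contractible.
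\end{Lemma}

\begin{proof}
Let $W_H$ be the span of the vectors $gv-v$ for $g\in H$ and $v\in S$.
This is a non-zero $H$-invariant subspace.
Choose an integer $u$ such that $u|H|\equiv1\pmod m$.
If $\varphi$ is an $m$-good function, then so is
$$\overline\varphi:=u\sum_{g\in H}\varphi\circ g.$$
The function $\overline\varphi$ vanishes on $W_H$.
If $\varphi$ vanishes on an $H$-invariant subspace $W$, then $\overline\varphi$ vanishes on $W+W_H$.
Hence $W_H\in P^H$, and $W+W_H\in P^H$ for every $W\in P^H$.
The inclusions $W\subset W+W_H\supset W_H$ give a homotopy from the identity map of $|P^H|$ to a constant map.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:van}]
Fix $n\ge\rk S$.
For a subgroup $\Gamma\subset G$ denote $H_\Gamma:=H^n_\Gamma(\Cone|P|,|P|;\pi)$.
If $\Gamma$ is trivial, then $H_\Gamma=0$ for dimension reasons.

Let $\Gamma$ be a non-trivial $p$-subgroup, where the prime $p$ does not divide $m$.
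Denote by $D\subset|P|$ the union of the subcomplexes $|P|^H$ over all non-trivial subgroups $H\subset\Gamma$.
Any intersection of these finitely many subcomplexes is the fixed point set of the subgroup generated by the corresponding groups $H$.
So by Lemma \ref{l:fixed} all such intersections are non-empty and contractible.
Hence $D$ is non-empty and contractible.
Therefore the inclusion $|P|\to|P|\cup\Cone D$ is a homotopy equivalence, and
$$H_\Gamma\cong H^n_\Gamma(\Cone|P|,|P|\cup\Cone D;\pi).$$
The group $\Gamma$ acts freely on the cells of $\Cone|P|$ outside $|P|\cup\Cone D$.
So the latter cohomology group is computed from equivariant cellular cochains.
There are no cells of dimension $n$, hence $H_\Gamma=0$.

The composition of the restriction $H_G\to H_\Gamma$ and the transfer is multiplication by the index of $\Gamma$.
Taking $\Gamma$ trivial, we see that $H_G$ is annihilated by $|G|$.
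Taking $\Gamma$ to be a Sylow $p$-subgroup, we see that for each prime $p$ not dividing $m$ the group $H_G$ is annihilated by an integer coprime to $p$.
So $H_G$ is annihilated by a power of $m$.
Since $H_G$ is a $\Z[1/m]$-module, it is zero.
\end{proof}

\noindent{\it A star below indicates a book or a survey.}

\begin{thebibliography}{AMSW}

\bibitem[AKS]{AKS} \emph{S. Avvakumov, R. Karasev and A. Skopenkov.} Stronger counterexamples to the topological Tverberg conjecture, Combinatorica, 43 (2023); arXiv:1908.08731.

\bibitem[AMSW]{AMSW} \emph{S. Avvakumov, I. Mabillard, A. Skopenkov and U. Wagner.} Eliminating higher-multiplicity intersections, III. Codimension 2, Israel J. Math., 245 (2021); arXiv:1511.03501.

\bibitem[BFS]{BFS} \emph{P. V. M. Blagojevi\'c, F. Frick and N. Sadovek.} The admissible-prescribable conjecture, arXiv:2612.02152.

\bibitem[BFZ]{BFZ} \emph{P. V. M. Blagojevi\'c, F. Frick and G. M. Ziegler.} Barycenters of polytope skeleta and counterexamples to the topological Tverberg conjecture, via constraints, J. Eur. Math. Soc., 21 (2019); arXiv:1510.07984.

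\bibitem[BG19]{BG19} \emph{J. Brakensiek and V. Guruswami.} An algorithmic blend of LPs and ring equations for promise CSPs, Proc. ACM-SIAM Symposium on Discrete Algorithms, 2019.

\bibitem[BK72]{BK72} * \emph{A. K. Bousfield and D. M. Kan.} Homotopy limits, completions and localizations, Lecture Notes in Math., 304, Springer, 1972.

\bibitem[BM11]{BM11} \emph{C. Berger and I. Moerdijk.} On an extension of the notion of Reedy category, Math. Z., 269 (2011), 977--1004.

\bibitem[Br75]{Br75} \emph{K. S. Brown.} Euler characteristics of groups: the $p$-fractional part, Invent. Math., 29 (1975), 1--5.

\bibitem[BSS]{BSS} \emph{I. B\'ar\'any, S. B. Shlosman and A. Sz\H ucs.} On a topological generalization of a theorem of Tverberg, J. London Math. Soc. (2), 23 (1981), 158--164.

\bibitem[Fr15]{Fr15} \emph{F. Frick.} Counterexamples to the topological Tverberg conjecture, arXiv:1502.00947.

\bibitem[FS20]{FS20} \emph{F. Frick and P. Sober\'on.} The topological Tverberg problem beyond prime powers, arXiv:2005.05251 (version of 2023, with an erratum).

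\bibitem[GK15]{GK15} \emph{T. G. Goodwillie and J. R. Klein.} Multiple disjunction for spaces of smooth embeddings, J. Topol., 8 (2015), 651--674.

\bibitem[Go92]{Go92} \emph{T. G. Goodwillie.} Calculus II: Analytic functors, $K$-Theory, 5 (1992), 295--332.

\bibitem[Gr10]{Gr10} \emph{M. Gromov.} Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry, Geom. Funct. Anal., 20 (2010), 416--526.

\bibitem[Me17]{Me17} \emph{S. A. Melikhov.} Lifting generic maps to embeddings. The double point obstruction, arXiv:1711.03518.

\bibitem[MW15]{MW15} \emph{I. Mabillard and U. Wagner.} Eliminating higher-multiplicity intersections, I. A Whitney trick for Tverberg-type problems, arXiv:1508.02349.

\bibitem[MW16]{MW16} \emph{I. Mabillard and U. Wagner.} Eliminating higher-multiplicity intersections, II. The deleted product criterion in the $r$-metastable range, arXiv:1601.00876.

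\bibitem[Oz]{Oz} \emph{M. \"Ozaydin.} Equivariant maps for the symmetric group, preprint, University of Wisconsin--Madison, 1987.

\bibitem[Qu78]{Qu78} \emph{D. Quillen.} Homotopy properties of the poset of nontrivial $p$-subgroups of a group, Adv. Math., 28 (1978), 101--128.

\bibitem[Sk16]{Sk16} * \emph{A. Skopenkov.} A user's guide to the topological Tverberg conjecture, Russian Math. Surveys, 73 (2018); arXiv:1605.05141.

\bibitem[Sk17]{Sk17} \emph{A. Skopenkov.} Eliminating higher-multiplicity intersections in the metastable dimension range, arXiv:1704.00143.

\bibitem[Vo96]{Vo96} \emph{A. Yu. Volovikov.} On a topological generalization of the Tverberg theorem, Math. Notes, 59 (1996), 324--326.

\bibitem[We99]{We99} \emph{M. Weiss.} Embeddings from the point of view of immersion theory: Part I, Geom. Topol., 3 (1999), 67--101.

\end{thebibliography}

\end{document}
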